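\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\eps}{\epsilon}
\newcommand{\he}{\hat\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defn}[theo]{Definition}
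\newtheorem{ass}[theo]{Assumption}
\numberwithin{equation}{section}

\title{Cellular and spinning detonations of the\\ reactive Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Detonation fronts in gases usually carry transverse waves, which either cross one another to form cells or run along the front in one direction. We prove that the reactive Navier--Stokes equations for a polytropic gas with one-step kinetics have exact solutions of both kinds. The only spectral hypothesis is that the function appearing in Erpenbeck's high frequency instability criterion, an explicit functional of the inviscid profile, changes sign. We verify this for Arrhenius rates over a range of parameters that includes the standard benchmark mixture. If the transport coefficients have small size $\mu$, outside a discrete set of values, then at least $c\mu^{-1/2}$ families of cellular and of spinning detonations bifurcate from the planar wave. Their cell widths range from a size independent of $\mu$ down to size $\mu^{1/2}$. We also determine how viscosity changes Erpenbeck's unstable eigenvalues. No information about the stability of the viscous von Neumann shock is needed: resonances with its spectrum are excluded by analytic continuation in the viscosity.
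\end{abstract}

\tableofcontents

\section{Introduction}

When viscosity, heat conduction and species diffusion are retained, a polytropic gas undergoing a one-step exothermic reaction obeys the reactive Navier--Stokes system
\begin{align}\label{rNS}
\begin{split}
&D_t\rho+\rho\Div\bu=0,\\
&\rho D_t\bu+\nabla p=\mu\Div\mathsf S,\\
&c_v\rho D_tT+p\Div\bu=\mu(d_3\Delta T+\mathsf S:\nabla\bu)+q\rho\lambda\phi(T),\\
&\rho D_t\lambda=\mu d_4\Delta\lambda-\rho\lambda\phi(T).
\end{split}
\end{align}
Here $D_t=\partial_t+\bu\cdot\nabla$, $p=\rho T$, $c_v=1/(\gamma-1)$ with $\gamma>1$, $\lambda$ is the mass fraction of reactant, $q>0$ is the heat release, and
$\mathsf S=d_1(\nabla\bu+\nabla\bu^t)+(d_2-d_1)(\Div\bu)I$.
The constants $d_1,d_3,d_4>0$ and $d_2\ge0$ are fixed, and $\mu>0$ is small. Setting $\mu=0$ gives the ZND model. Until section \ref{bif} we work in two space dimensions, and we write $\bu=(u,v)$, $U=(u,v,T,\lambda)$, $W=(\rho,U)$. The sound speed is $c=\sqrt{\gamma T}$.

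A planar ZND detonation $w(x)$ equals an unburnt state $W_-=(\rho_-,u_-,0,T_-,1)$ of Mach number $M=u_-/c_->1$ in $x<0$. It jumps at $x=0$ across the von Neumann shock and then burns down to a state $W_\infty$ with $\lambda=0$. For small $\mu$ it is accompanied by a smooth steady solution $\bar W=\bar W^\mu(x)$ of \eqref{rNS} with the same end states \cite{GS,Wi}. We call $\tau$ an \emph{eigenvalue at wavenumber $\eps$} if the linearization of \eqref{rNS} about $\bar W$ has a nonzero solution
\begin{align}\label{mode}
e^{\tau t+i\eps y}\dot W(x),\qquad \dot W(\pm\infty)=0.
\end{align}

The fronts seen in experiments are seldom planar. They are cellular or spinning \cite{FD}. The accepted explanation is that the planar wave is unstable to modes \eqref{mode} and that the patterns bifurcate from it. This is supported by numerical and formal asymptotic work, for example \cite{KS,CHW}. The rigorous theory has supplied separate parts of the picture. For the ZND model, Erpenbeck \cite{Er} found an explicit criterion for instability at large $\eps$, which was proved by Lafitte, Williams and Zumbrun \cite{LWZ1}; see also \cite{LWZ2}. Zumbrun \cite{Z1} related the viscous and inviscid spectra in one space dimension. The meaning of Erpenbeck's instability for the viscous equations is posed as an open problem in both \cite{Z1} and \cite{LWZ1}. On the nonlinear side, Texier and Zumbrun proved Hopf bifurcation theorems for one-dimensional viscous detonations \cite{TZ2} and for transverse modes of semilinear models \cite{TZ1}. Pogan, Yao and Zumbrun \cite{PYZ} treated $O(2)$ Hopf bifurcation for a class of systems which does not contain gas dynamics. These bifurcation theorems assume that a pair of eigenvalues crosses the imaginary axis and that the rest of the spectrum does not interfere. We know of no earlier existence proof for a nonplanar periodic detonation of \eqref{rNS}.

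The purpose of this paper is to give one. There are three difficulties. First, Erpenbeck's modes must be followed, through the viscous shock layer and their turning points, up to the wavenumbers $\eps\sim\mu^{-1/2}$ at which viscosity stabilizes them. Second, the continuity equation loses a derivative. The third and most serious difficulty is resonance. A periodic solution contains every harmonic of the basic mode. These include harmonics of frequency $1/\mu$, where the spectrum is that of a large amplitude multidimensional Navier--Stokes shock and our asymptotics say nothing.

\subsection{Assumptions}

\begin{ass}\label{A1}
The detonation is overdriven: $a:=c^2-u^2$, evaluated on $w$, is bounded below by a positive constant on $x>0$. The rate $\phi\ge0$ is smooth. It vanishes for $T\le T_i$, where $T_i>T_-$, and it is positive and real-analytic for $T>T_a$, where $T_a<\inf_{x>0}T(x)$.
\end{ass}

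This covers the Arrhenius law $\phi=k_0e^{-E/T}$ with the usual ignition cutoff. Unless stated otherwise, $\rho,u,c,a$ and $\kappa:=u/c$ are evaluated on $w(x)$, $x\ge0$, and the argument $0$ means $0+$. The quantities $m=\rho u$ and $p+mu$ are constant, and
\begin{align}\label{znd}
au'=(\gamma-1)q\lambda\phi(T)>0,\quad a'=\frac{c^2u'}{u}\big(1-(\gamma+2)\kappa^2\big),\quad
\kappa(0)^2=\frac{(\gamma-1)M^2+2}{2\gamma M^2-\gamma+1}.
\end{align}
We suppose that $a'(0)>0$, which is the same as $(2-\gamma)M^2>3$. Since $\kappa$ increases with $x$, the function $a$ either increases, or increases to a nondegenerate maximum and then decreases. These are the cases I and M of \cite{Er,LWZ1}. Put
\[
\zeta_0=\sqrt{a(0)},\quad \zeta_M=\sup\sqrt a,\quad \zeta_\infty=\sqrt{a(\infty)},\quad I=(\zeta_0,\zeta_M),\quad \cE=\{\zeta_0,\zeta_M,\zeta_\infty\}.
\]
For $\zeta\in I$ let $x_*$ be the first root of $a(x)=\zeta^2$, let $\sigma=\sqrt{\zeta^2-a}$, and define
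\begin{align}\label{betas}
\beta_1=\int_0^{x_*}\frac{2c\sigma}{a}\,dx,\qquad
(\beta_2,\beta_3,\beta_4)=\int_0^{x_*}(g,1,g_v)\,\frac{2c\zeta}{a\sigma}\,dx,
\end{align}
where, with $\Theta=T\phi'(T)/\phi(T)$ and $b_0=d_1+d_2+(\gamma-1)^2d_3/\gamma$,
\begin{align}\label{gains}
g=\frac{u'}2\Big(\frac{2a}{\zeta^2+u^2}-\gamma-\kappa^2+(\gamma-1)(1-\kappa^2)\Theta\Big),\qquad
g_v=\frac{b_0(c^2\zeta^2+3u^2\sigma^2)}{2\rho a^2}.
\end{align}
The substitution $a(x)=a(0)+t(\zeta^2-a(0))$ shows that the $\beta_i$ are real-analytic on $I$. We have $\beta_1,\beta_3,\beta_4>0$, $\beta_1'=\beta_3$ and $\beta_1(\zeta_0+)=0$. Finally, with $\ell=\sigma(0)/\zeta$, set
\begin{align}\label{G}
r(\zeta)=\frac{\ell^2-2\kappa(0)\ell+M^{-2}}{\ell^2+2\kappa(0)\ell+M^{-2}},\qquad G(\zeta)=\beta_2(\zeta)+\log|r(\zeta)|.
\end{align}
A sound wave with transverse phase speed $\zeta\in I$ is trapped between the shock and $x_*$. The number $r$ is its reflection coefficient at the shock, and $e^G$ is its gain in one round trip. Erpenbeck's criterion for instability \cite[Theorem 5.3]{LWZ1} is $G(\zeta)>0$. The functions $\beta_1,\beta_2,\beta_3$ and $r$ are his, and $\beta_4$ measures the viscous loss.

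\begin{ass}\label{A2}
We have $a'(0)>0$, and $G$ changes sign at some $\zeta_*\in I\setminus\{\zeta_\infty\}$.
\end{ass}

\subsection{Main results}

By a \emph{periodic detonation} we mean a classical solution of \eqref{rNS} which has period $2\pi/\omega$ in $t$ and period $2\pi/\eps$ in $y$, and which tends exponentially to $W_-$ and $W_\infty$ as $x\to\mp\infty$. A nonplanar one is \emph{spinning} if it depends only on $x$ and $\omega t+\eps y$. It is \emph{cellular} if it is invariant under the reflection $(y,v)\mapsto(-y,-v)$. A cellular detonation solves \eqref{rNS} in the channel $0<y<n\pi/\eps$, for any $n\ge1$, with impermeable, insulated, free-slip walls.

Our main result is Theorem \ref{main}. Under Assumptions \ref{A1} and \ref{A2}, it gives the following.

\emph{For every small $\mu$ outside a discrete set, and every integer $j$ with $j_0\le j\le c_0\mu^{-1/2}$, both cellular and spinning detonations bifurcate from $\bar W^\mu$ at a wavenumber comparable to $j$. In a channel of any fixed width outside a countable set, cellular detonations bifurcate at an infinite sequence of viscosities tending to zero. At the same parameter values there bifurcate three-dimensional cellular detonations in a square duct.}

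Corollary \ref{arr} verifies Assumption \ref{A2} for the Arrhenius law under explicit algebraic conditions. They hold for the benchmark mixture $\gamma=1.2$, $q=E=50\,T_-$ at all speeds sufficiently close to the Chapman--Jouguet speed.

The linear result behind this is Theorem \ref{linear}. It shows that, when $\mu\eps^2$ is bounded, Erpenbeck's unstable eigenvalues become
\begin{align}\label{intro-eig}
\tau=i\zeta\eps+\frac{G(\zeta)-\mu\eps^2\beta_4(\zeta)}{\beta_3(\zeta)}+o(1)\qquad(\eps\to\infty).
\end{align}
Thus the instability survives for all small $\mu$, and at phase speed $\zeta$ it is cut off at $\eps\approx(G/\mu\beta_4)^{1/2}$.

Resonance is treated in section \ref{neutral}. The parameters at which the $j$th mode is neutral contain a real-analytic curve along which $\mu\to0$ while the frequency stays bounded. Any given harmonic, however high, is therefore within reach of our asymptotics at \emph{some} point of this curve. We show that it is nonresonant at such a point. By analyticity it can then be resonant only at isolated points.

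\subsection{Discussion and open problems}

The solutions constructed here are smooth and have small amplitude, and we obtain no lower bound, uniform in $\mu$, for the range of amplitudes. We do not study their stability. It would be very interesting to continue them to the large amplitude fronts with triple points that are seen in experiments. Chapman--Jouguet waves and no-slip walls are not covered. If $G\ge0$ on all of $I$, Theorem \ref{linear} still applies, but our nonresonance argument does not.

\section{Planar viscous detonations}

\subsection{The profile}

A steady planar solution has $\rho=m/u$ and $v=0$, and it is described by $Y=(u,T,\lambda,\Lambda)$, where
\begin{align}\label{prof}
\begin{split}
&\mu(d_1+d_2)u'=m(u+T/u)-m(u_-+T_-/u_-),\\
&\mu d_3T'=m\big(\gamma c_v(T-T_-)+\tfrac12(u^2-u_-^2)+q(\Lambda-1)\big)-\mu(d_1+d_2)uu',\\
&\mu d_4\lambda'=m(\lambda-\Lambda),\qquad \Lambda'=-\lambda\phi(T)/u.
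\end{split}
\end{align}
Let $z=x/\mu$. Let $Y^0(z)$ be the profile of the inert von Neumann shock, with $\lambda=\Lambda=1$. It exists and has $T_z>0$ by \cite{Gi}. Let $Y^{\rm znd}(x)$ be the ZND profile, with $\Lambda=\lambda$. We use the existence theorem of Gasser and Szmolyan \cite{GS} (see also \cite{Wi}) in the following form.

\begin{prop}\label{profile}
There are $\mu_0,\vartheta>0$ such that for $0<\mu<\mu_0$ the system \eqref{prof} has a connecting orbit $Y^\mu$, continuous in $\mu$, along which the three-dimensional unstable manifold of $Y_-$ meets the two-dimensional stable manifold of $Y_\infty$ transversally. As $\mu\to0$, $Y^\mu(\mu z)\to Y^0(z)$ locally uniformly, and $|Y^\mu(\mu z)-Y_-|\le Ce^{\vartheta z}$ for $z\le0$. On $x\ge0$ there is a second solution $Y^s$ of \eqref{prof} with
\[
|Y^\mu-Y^s|\le Ce^{-\vartheta x/\mu},\qquad |\partial_x^k(Y^s-Y^{\rm znd})|\le C\mu e^{-\vartheta x},\quad k\le3.
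\]
\end{prop}

The estimates are the usual ones of Fenichel's theory \cite{Fe}. The variables $(u,T,\lambda)$ are fast, and $Y_-$ is a source of the fast system. The ZND profile runs along a curve of rest points of that system with one stable and two unstable directions. The solution $Y^s$ is the orbit on the perturbed slow manifold whose stable fibres contain $Y^\mu$.

\subsection{The eigenvalue equation}

Write \eqref{rNS} as $\cP(W)=0$, and let $L(\tau,\eps)$ be its linearization about $\bar W$ acting on modes \eqref{mode}. There is a smooth $4\times5$ matrix $Q(W)$ of rank four such that $Q(W)\cP(W)=0$ are the conservation laws for mass, momentum and total energy, chemical energy included.

Let $f_0(W),f_1(W),f_2(W)$ be the densities and inviscid fluxes of mass, momentum, gas energy and reactant. Let $F\in\mathbb C^5$ be the linearized $x$-flux, viscous part included. Its first component determines $\dot\rho$ from $\dot U$, and the others determine $\dot U_z$. So $L\dot W=0$ is equivalent to a $9\times9$ system
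\begin{align}\label{ode}
F_z=\cC\dot U+\cD F,\qquad \dot U_z=\cN\dot U+\cK F.
\end{align}
After derivatives of the profile are eliminated by \eqref{prof}, the coefficients are polynomials in $(\mu\tau,\mu\eps,\mu)$ that depend smoothly on $Y^\mu$. The first equation reads
\begin{align}\label{flux}
F_z=-\mu\tau f_0'\dot W-i\mu\eps\,(\text{linearized $y$-flux})+\mu\,(\text{linearized reaction term}),
\end{align}
so $\cC$ and $\cD$ vanish at $(\mu\tau,\mu\eps,\mu)=0$. At that point $\cN$ is the Jacobian of the fast part of \eqref{prof}, together with the eigenvalue $m/d_1$ belonging to $\dot v$. It has four unstable eigenvalues at $Y_-$. Along $Y^{\rm znd}$ it has one stable and three unstable eigenvalues.

We write $H^s_{\delta_0}$ for the Sobolev space on $\R$ with weight $e^{\delta_0\langle x\rangle}$, and we regard $L$ as a map from $(H^2_{\delta_0})^5$ to $H^1_{\delta_0}\times(H^0_{\delta_0})^4$.

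\begin{lem}\label{evans}
Let $\mu>0$ be small.

a) If $\Re\tau\ge0$, $\eps\in\R$ and $(\tau,\eps)\ne0$, both limiting matrices of \eqref{ode} are hyperbolic with four unstable eigenvalues. For small $\delta_0\ge0$, $L(\tau,\eps)$ is Fredholm of index zero.

b) Near each such point the eigenvalues are the zeros of a function $D(\tau,\eps,\mu)$ which is analytic in all three variables.

c) For small $\delta_0>0$ the kernel of $L(0,0)$ is spanned by $\bar W'$, and its range is $\{f:\int Q(\bar W)f\,dx=0\}$.
\end{lem}

\begin{proof}
\textbf{1. }Consider a solution $e^{\tau t+ikx+i\eps y}\dot W$, with $k$ real, of the equations linearized at an end state. The last equation decouples and gives $\dot\lambda=0$. If $(k,\eps)\neq0$, the energy identity gives $\dot\bu=0$ and $\dot T=0$, and then the momentum equation gives $\dot\rho=0$. If $(k,\eps)=0$, then $\tau\ne0$ and again $\dot W=0$. So the limiting matrices are hyperbolic, and it suffices to count eigenvalues for $\eps=0$ and small $\tau>0$.

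At $\tau=0$ the matrix at $-\infty$ has five zero and four unstable eigenvalues. The matrix at $+\infty$ has four zero, two stable and three unstable eigenvalues. To first order the zero eigenvalues become $-\mu\tau$ divided by the characteristic speeds. These speeds are all positive, except for $u-c$ at $+\infty$. This gives the count. By \cite{Pa} the index of $L$ is the sum of the dimensions of the spaces of solutions decaying at the two ends, minus nine. This proves (a).

\textbf{2. }At $(\tau,\eps)=0$ the index is $4+2-9=-3$. The four conserved fluxes vanish on a decaying solution. Such a solution therefore has $\dot v=0$ and solves the variational equation of \eqref{prof}, so by transversality it is a multiple of $\bar W'$. The range thus has codimension four, and it is annihilated by the four functionals in (c).

\textbf{3. }For (b) we must deal with the cutoff in $\phi$. Choose $T_1\in(T_-,T_i)$ and $T_2\in(T_a,\inf_{x>0}T)$. By Proposition \ref{profile}, $Y^\mu$ crosses the slab $T_1\le T\le T_2$ exactly once, with $T'>0$. Inside the slab take $T$ as the independent variable in \eqref{prof} and \eqref{ode}. Then $\phi$ and $\phi'$ are given coefficients, and the equations are analytic in the unknowns and parameters. So the transition maps across the slab are analytic. Outside the slab all the equations are analytic.

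The unstable manifold of $Y_-$ meets $T=T_1$ in an open subset of $\{\Lambda=1\}$. By transversality and the analytic stable manifold theorem, the points where $Y^\mu$ enters and leaves the slab are therefore analytic in $\mu$. The two tails of the orbit extend to nearby complex $\mu$ and converge exponentially, uniformly in $\mu$. Hence the subspaces of solutions of \eqref{ode} decaying at $\pm\infty$ are analytic in $(\tau,\eps,\mu)$. Let $D$ be the determinant of analytic bases of these subspaces at $T=T_2$.
\end{proof}

By reflection and complex conjugation, whether $i\omega$ is an eigenvalue at wavenumber $\eps$ depends only on $|\omega|$ and $|\eps|$.

\section{Reduction to a system on the reaction zone}

In this section and the next we introduce a small parameter $h$ by
\begin{align}\label{scale}
\tau=\frac{i\zeta}h+\nu,\qquad \eps=\frac{\he}h,\qquad \mu=Bh^2,\qquad |\nu|\le C_0,\quad 0<B\le C_0.
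\end{align}
Here $C_0$ is arbitrary and fixed, and $(\zeta,\he)$ lies in a compact subset of $[0,\infty)^2\setminus0$. The symbols $O$ and $o$ refer to $h\to0$ and are uniform in the other parameters. In particular they are uniform as $B\to0$.

The next proposition replaces the shock layer by a boundary condition. Related reductions were made in \cite{ZS} for inert shocks at low frequency and in \cite{Z1} for one-dimensional detonations.

\begin{prop}\label{reduce}
For small $h$ there are a $5\times5$ system
\begin{align}\label{slow}
h\dot W'=P\dot W,\qquad P=P_0+hP_1+h^2P_2,\qquad x\ge0,
\end{align}
and a bounded vector $\dot W_0$, both holomorphic in $\nu$, with the following properties.

a) $P_0(x,\zeta,\he)$ is the principal part of the ZND equations linearized about $w$. The matrix $P_0+hP_1$ is obtained by adding to those equations the second order terms of \eqref{rNS}, with $\mu\partial_j\partial_k$ replaced by $B\nabla_j\nabla_k$, where $(\nabla_1,\nabla_2)=(P_0,i\he)$. The matrix $P_2$ is bounded, and $P_2=P_2(\infty)+O(e^{-\vartheta x})$.

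b) The pressure and velocity components of $\dot W_0$ are
\begin{align}\label{RH}
(\dot p,\dot u,\dot v)=\big(-2im\zeta,\ i(1+M^{-2})\zeta,\ i(1-M^{-2})u_-\he\big)+o(1).
\end{align}

c) Near any point with $\Re\tau\ge0$, the number $\tau$ is an eigenvalue if and only if the solution of \eqref{slow} with $\dot W(0)=\dot W_0$ decays. The eigenspace is then one-dimensional.
\end{prop}

\begin{proof}
\textbf{1. }Put $\varrho=\mu/h=Bh$, so that $\cC,\cD=O(\varrho)$. A superscript $s$ will mean that a coefficient is evaluated on $Y^s$ in place of $Y^\mu$. The graph $\dot U=\Gamma F$ is invariant for the system with these coefficients if
\begin{align}\label{ric}
\Gamma_z=\cN^s\Gamma+\cK^s-\Gamma(\cC^s\Gamma+\cD^s).
\end{align}
By the implicit function theorem the right side has a zero $\Gamma^*=-(\cN^s)^{-1}\cK^s+O(\varrho)$, which is a smooth function of $Y^s$ and the parameters. It solves \eqref{ric} with error $O(\mu e^{-\vartheta x})$. The matrix $\cN^s$ is hyperbolic and varies slowly in $z$, so it has an exponential dichotomy on $z\ge0$ with uniform constants \cite[Lecture 6]{Co}. A contraction argument then gives an exact solution $\Gamma=\Gamma^*+O(\mu e^{-\vartheta x})$. On its graph,
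\begin{align}\label{slowF}
hF'=\varrho^{-1}(\cC^s\Gamma+\cD^s)F=\big[\varrho^{-1}(\cC^s\Gamma^*+\cD^s)+O(h^2e^{-\vartheta x})\big]F.
\end{align}
The first matrix in the bracket is a smooth function of $(Y^s,h\tau,\he,h,\varrho)$.

Pass from $F$ to the vector $\dot W$ determined by $F$ and $\dot U=\Gamma^*F$. This change of variables is $f_1'(w)^{-1}+O(h)$. Taylor expansion in $h$ gives the form \eqref{slow} and the assertion about $P_2$. The algebraic equation for $\Gamma^*$ says that $F$ is the linearized flux of $\dot W$, with $\partial_z$ replaced by $\varrho P_0$ in the viscous part, up to a matrix which is $O(\mu)$ in $C^1$. Inserting this in \eqref{flux} gives the description of $P_0+hP_1$.

\textbf{2. }Fix $\vartheta_1>0$ small compared with $\vartheta$ and with the spectral gaps of $\cN$. Let $E^\pm$ be the spaces of solutions of \eqref{ode} which are $O(e^{\vartheta_1z})$ as $z\to\pm\infty$. Outside a fixed $z$-interval, the matrix of \eqref{ode} varies slowly, and its spectrum is close to that of $\cN$ together with a fivefold zero. After subtraction of $\vartheta_1$ it thus has uniform dichotomies on both half-lines. So $\dim E^-=4$ and $\dim E^+=6$. These spaces are holomorphic in $\nu$, and as $h\to0$ they converge, with uniform bounds, to the corresponding spaces for the profile $Y^0$ at $(\mu\tau,\mu\eps,\mu)=0$.

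In the limiting system $F$ is constant and $E^-=\{F=0\}$. The space $E^+\cap\{F=0\}$ is spanned by the translation mode $(F,\dot U)=(0,U^0_z)$. Since $4+6-1=9$, the intersection is transversal. Therefore, for small $h$, $E^-\cap E^+$ is spanned by a single solution $(F,\dot U)$. It is holomorphic in $\nu$, is bounded by $Ce^{\vartheta_1z}$, and converges locally uniformly to the translation mode.

\textbf{3. }On $z\ge0$ the function $\tilde U=\dot U-\Gamma F$ satisfies
\begin{align*}
\tilde U_z&=(\cN^s-\Gamma\cC^s)\tilde U+O(e^{(\vartheta_1-\vartheta)z}),\\
F_z&=(\cC^s\Gamma+\cD^s)F+\cC^s\tilde U+O(\varrho e^{(\vartheta_1-\vartheta)z}).
\end{align*}
The dichotomy gives $\tilde U=O(e^{-\vartheta_1z})$. Solutions of \eqref{slowF} grow at most like $e^{C\varrho|z|}$, so we may integrate the second equation from infinity. This gives $F=F^s+O(\varrho e^{-\vartheta_1z})$ for a solution $F^s$ of \eqref{slowF}. By Lemma \ref{evans}(a), $E^-$ is the space of solutions decaying at $-\infty$. So $\tau$ is an eigenvalue exactly when $F^s$ decays, and the eigenspace is then $E^-\cap E^+$.

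\textbf{4. }Divide \eqref{flux} by $\varrho$ and integrate from $-\infty$ to a fixed $z$. As $h\to0$, the integrand tends to the $z$-derivative of $-i\zeta f_0-i\he\,(y\text{-flux})$ along $Y^0$. Letting $z\to\infty$ afterwards and using step 3, we obtain
\[
-\varrho^{-1}F^s(0)=i\zeta[f_0]+i\he[f_2]+o(1),
\]
where brackets denote jumps across the von Neumann shock. This is the linearized Rankine--Hugoniot relation for an inert shock with displaced front and unperturbed upstream state. If $u_n$ is the incoming normal velocity relative to such a front, the pressure jump is $\frac2{\gamma+1}\rho_-(u_n^2-c_-^2)$. The velocity jump is normal to the front and equals $-\frac2{\gamma+1}(u_n-c_-^2/u_n)$. Linearizing these gives $\frac2{\gamma+1}$ times the vector in \eqref{RH}. We take $\dot W_0$ to be the vector corresponding to $-\frac{\gamma+1}{2\varrho}F^s(0)$.
\end{proof}

Put $S=a\he^2-\zeta^2$, and introduce the coordinates
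\[
\dot W^a=(\dot\chi,\dot p),\quad \dot\chi=i\zeta\dot u-i\he u\dot v,\qquad
\dot W^c=\big(i\zeta\dot v+i\he(u\dot u+\dot p/\rho),\ \dot p-c^2\dot\rho,\ \dot\lambda\big).
\]
We call $\{\dot W^c=0\}$ the acoustic subspace and $\{\dot W^a=0\}$ the convective subspace. The following computation is done in section \ref{coeff}.

\begin{lem}\label{block}
After a further change of variables of the form $I+O(h)$,
\[
P=\diag\Big(P^a,\ -\frac{i\zeta}uI_3+hP^c_1\Big)+h^2P_2,\qquad
P^a=\frac{i\zeta u}aI-\frac1a\begin{pmatrix}0&S/\rho\\ \rho c^2&0\end{pmatrix}+hP^a_1,
\]
with $P_1^a,P_1^c$ smooth and $P_2$ as before. Define $R$ by
$-\det(P^a-\frac12\tr P^a)=\frac{c^2}{a^2}(S+hR)+O(h^2)$.
If $\he=1$, then at points where $S<0$,
\begin{align}\label{R}
R=2i\zeta(\nu-g+Bg_v).
\end{align}
\end{lem}

The jump conditions give $a(0)=u(0)u_-(1-M^{-2})$. So \eqref{RH} becomes
\begin{align}\label{W0}
\dot W_0^a=\big(S(0)-\zeta^2/M^2,\ -2im\zeta\big)+o(1).
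\end{align}

\section{Matching arguments and the viscous stability function}

As in \cite{Er,LWZ1} we study the transposed system
\begin{align}\label{adj}
h\theta'=-P^t\theta.
\end{align}
Let $s=\sqrt S$ where $S\geq0$, and $s=i\sqrt{-S}$ where $S<0$. The eigenvalues of $-P_0^t$ are
\[
k_1=-\frac{i\zeta u+cs}a,\qquad k_2=-\frac{i\zeta u-cs}a,\qquad k_3=\frac{i\zeta}u\ \text{ (triple)}.
\]
They are distinct where $S\neq0$. The first two have the eigenvectors $t_{1,2}=(1,\mp s/\rho c,0,0,0)$. By \eqref{W0}, $t_i(0)\cdot\dot W_0=L_i+o(1)$, where
\begin{align}\label{L12}
L_{1,2}=\big(S-\zeta^2/M^2\pm2i\kappa\zeta s\big)\big|_{x=0}.
\end{align}
Considering $S(0)>0$ and $S(0)\le0$ separately, we see that $L_1$ never vanishes. For $\he=1$ and $\zeta\in I$ we have $L_2/L_1=r(\zeta)$.

In sections \ref{s:tail} and \ref{s:turn} we assume that
\begin{align}\label{nonexc}
(\zeta,\he)=(1,0),\quad\text{or else}\quad \he=1\text{ and $\zeta$ lies in a compact subset of }[0,\infty)\setminus\cE.
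\end{align}
Then $S$ is nonzero at $0$ and at $\infty$, and it has at most two zeros, which are simple.

\subsection{The unbounded interval}\label{s:tail}

\begin{lem}\label{tail}
Suppose $|S|$ is bounded below on $[x_2,\infty)$. There is $\delta>0$ such that, for $\Re\nu\geq-\delta$, equation \eqref{adj} has a solution $\theta$, holomorphic in $\nu$, with $\theta(x_2)=t_1+O(h)$. Near any point with $\Re\tau\ge0$, a solution of \eqref{slow} decays if and only if $\theta\cdot\dot W=0$.
\end{lem}

\begin{proof}
\textbf{1. }Block-diagonalize $P_0+hP_1+h^2P_2(\infty)$ at each $x$. The derivative of the conjugator produces off-diagonal terms $O(he^{-\vartheta x})$, which a second conjugation reduces to $O(h^2e^{-\vartheta x})$. Equation \eqref{adj} becomes
\[
\tilde\theta'=\big(\diag(K_1,K_2,K_3)+O(he^{-\vartheta x})\big)\tilde\theta,\qquad K_i=h^{-1}k_i(x)+K_i^\infty+O(e^{-\vartheta x}),
\]
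where the $K_i^\infty$ are bounded and independent of $x$, and $K_3$ is $3\times3$.

\textbf{2. }We claim that for $\Re\nu\ge0$ we have $\Re K_1(\infty)<0$, while $K_2(\infty)$ and $K_3(\infty)$ have spectrum in the open right half-plane. The eigenvalues of the $-\mu K_i(\infty)$ are the five small eigenvalues of the limiting matrix of \eqref{ode}. Increase $\Re\tau$ to $\delta'/h$, with $\delta'$ small and fixed. The three groups stay separated, and by Lemma \ref{evans}(a) no eigenvalue meets the imaginary axis. At the end, the $hK_i(\infty)$ are within $O(h)$ of the $k_i$ with $i\zeta$ replaced by $i\zeta+\delta'$. Then $\Re s\ge\delta'$, so the signs are as claimed.

\textbf{3. }It follows that for $x\le x'$ the propagator of $K_i-K_1$ from $x'$ to $x$ is $O(e^{\vartheta(x'-x)/2})$. If $S>0$, this is clear from $\Re k_1<\Re k_3<\Re k_2$. If $S<0$, the $k_i$ are imaginary, and it follows from step 2 and the boundedness of the $K_i^\infty$. These matrices are uniformly Lipschitz in $\nu$, so the bound persists for $\Re\nu\ge-\delta$. As in the gap lemma of \cite{Z2,LWZ1}, the Volterra equation from $+\infty$ is then a contraction. It yields a solution $\tilde\theta=\exp(\int_{x_2}^xK_1)\,(e_1+O(he^{-\vartheta x}))$.

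When the signs in step 2 hold, this solution decays, and the decaying solutions of \eqref{slow} form a hyperplane. Since $\theta\cdot\dot W$ is constant, that hyperplane is $\theta\cdot\dot W=0$.
\end{proof}

\subsection{Turning points}\label{s:turn}

We cross the turning points on the real axis, using the normal form of Langer and Wasow \cite[\S29]{Wa}.

\begin{lem}\label{turn}
Let $\he=1$. Suppose $S$ has exactly one zero $x_*$ in $[x_1,x_2]$, which is simple and interior. Let $\theta$ solve \eqref{adj} with $\theta(x_2)=t_1+o(1)$. Then, up to a scalar factor,
\[
\theta(x_1)=\begin{cases}t_1+o(1),&a'(x_*)<0,\\ t_1+\alpha t_2+o(1),&a'(x_*)>0,\end{cases}
\qquad
\alpha=i\exp\Big(-\int_{x_1}^{x_*}\Big(\frac{2ic\sigma}{ha}+\frac{cR}{ia\sigma}\Big)dx\Big).
\]
\end{lem}

\begin{proof}
\textbf{1. }Define a smooth coordinate $\xi(x)$ by $\xi\xi'^2=c^2S/a^2$, $\xi(x_*)=0$. Write the acoustic part of $\theta$ as $\diag(1,a\xi'/\rho c^2)Z$. Remove the trace of the acoustic block by multiplying $\theta$ by a scalar exponential, whose modulus is bounded above and below. Apart from terms $O(h^2)$ we get
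\[
hZ_\xi=(\sA+h\sB)Z,\qquad \sA=\begin{pmatrix}0&1\\ \xi&0\end{pmatrix},\qquad \tr\sB=0,\qquad \tr(\sA\sB)=R_*:=\frac{c^2R}{a^2\xi'^2}.
\]
The function $f(\xi)=\int_0^1R_*(\xi t^2)\,dt$ solves $2\xi f_\xi+f=R_*$. Put $Z=e^{f\sA}\tilde Z$. This replaces $\sB$ by a traceless matrix $\tilde\sB$ with
\[
\tr(\sA\tilde\sB)=R_*-\tr\big(\sA(f\sA)_\xi\big)=0.
\]
If $(b_1,b_2)$ is the first row of $\tilde\sB$, then $\tilde\sB=[\sA,\mathsf T]$ with $\mathsf T=\big(\begin{smallmatrix}0&0\\ b_1&b_2\end{smallmatrix}\big)$. So the substitution $\tilde Z=(I-h\mathsf T)\hat Z$ removes $\tilde\sB$. The full system is now an $O(h^2)$ perturbation of the direct sum of $h\hat Z_\xi=\sA\hat Z$ and a $3\times3$ system with bounded propagator.

\textbf{2. }The solutions of $h\hat Z_\xi=\sA\hat Z$ are $(y,h^{1/3}y')(h^{-2/3}\xi)$, where $y$ is an Airy function. Let $\psi=\frac23\max(\xi,0)^{3/2}$. The unperturbed propagator between $\xi_1$ and $\xi_2$ is $O(h^{-1/3}e^{|\psi(\xi_1)-\psi(\xi_2)|/h})$. Since $\psi$ is monotone, Duhamel's formula shows that the perturbation changes it by $O(h^{1/3}e^{|\psi(\xi_1)-\psi(\xi_2)|/h})$. Between the two endpoints, where $\xi\ne0$, the unperturbed bound holds without the factor $h^{-1/3}$. In both cases below the main term has the full exponential size. We may therefore neglect the perturbation and the error in $\theta(x_2)$.

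\textbf{3. }If $a'(x_*)<0$, the data $t_1$ at $x_2$ correspond to a multiple of $y=\mathrm{Bi}\pm i\mathrm{Ai}$. At $x_1$ the function $\mathrm{Bi}$ dominates. It grows as $x$ decreases, so its direction is $t_1$.

If $a'(x_*)>0$, the data correspond to a multiple of $\mathrm{Ai}$. We have $\mathrm{Ai}(-t)\sim\pi^{-1/2}t^{-1/4}\cos(\frac23t^{3/2}-\frac\pi4)$. So at $x_1$ the ratio of the $t_2$ and $t_1$ components of $\hat Z$ is $i\exp(-\frac{4i}{3h}|\xi|^{3/2})+o(1)$, where $\frac23|\xi|^{3/2}=\int_{x_1}^{x_*}(c\sigma/a)\,dx$. The factor $e^{f\sA}$ multiplies this ratio by $\exp(2if|\xi|^{1/2})$. The last exponent vanishes at $x_*$, and its $x$-derivative is $cR/(ia\sigma)$.
\end{proof}

\begin{theo}\label{linear}
Suppose Assumption \ref{A1} holds and $a'(0)>0$, and let the parameters satisfy \eqref{scale} and \eqref{nonexc}. There are $\delta>0$ and, for small $h$, a function $V$ holomorphic in $\nu$ for $\Re\nu\geq-\delta$, whose zeros near any point with $\Re\tau\geq0$ are exactly the eigenvalues. If $\he=1$ and $\zeta\in I$, then $h=1/\eps$ and
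\begin{align}\label{V}
V=1+ir\exp\big(-i\eps\beta_1+\beta_2-\nu\beta_3-\mu\eps^2\beta_4\big)+o(1).
\end{align}
In all other cases $V=1+o(1)$.
\end{theo}

\begin{proof}
Start with the solution of Lemma \ref{tail}, and apply Lemma \ref{turn} at each zero of $S$, from right to left. A zero with $a'>0$ occurs only if $\he=1$ and $\zeta\in I$, and it is then the leftmost one. Normalize $\theta(0)$ to have $t_1$ component $1$, and put $V=\theta(0)\cdot\dot W_0/L_1$. The result follows from Proposition \ref{reduce}, \eqref{R} and \eqref{L12}.
\end{proof}

If $r(\zeta)\neq0$, $j$ is a large integer, and
\begin{align}\label{quant}
\eps\beta_1(\zeta)=2\pi j-\tfrac\pi2\operatorname{sgn}r(\zeta),
\end{align}
then \eqref{V} reads
\begin{align}\label{V2}
V=1-\exp(G-B\beta_4-\nu\beta_3)+o(1),\qquad B=\mu\eps^2.
\end{align}
When $G-B\beta_4$ is positive and bounded away from zero, Rouch\'e's theorem gives the unstable eigenvalue \eqref{intro-eig}. When it is negative and bounded away from zero, there is no eigenvalue with $\Re\nu\ge0$ and $|\nu|\le C_0$.

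\subsection{Strongly damped frequencies}

The next result covers every direction, including the exceptional ones.

\begin{prop}\label{damp}
There are $B_\sharp,h_\sharp>0$ such that $\tau$ is not an eigenvalue if $\zeta^2+\he^2=1$, $\nu=0$, $B=B_\sharp$ and $h\le h_\sharp$.
\end{prop}

\begin{proof}
\textbf{1. }Consider the energy flux and the dissipation
\begin{align*}
H&=u\Big(\frac T\rho|\dot\rho|^2+\rho|\dot\bu|^2+\frac{c_v\rho}T|\dot T|^2+\rho|\dot\lambda|^2\Big)+2\Re(\overline{\dot p}\,\dot u),\\
\Pi&=d_1|\nabla\dot\bu|^2+d_2|\nabla\cdot\dot\bu|^2+\frac{d_3}T|\nabla\dot T|^2+d_4|\nabla\dot\lambda|^2,
\end{align*}
where $\nabla=(P_0,i\he)$ acts on the whole vector $\dot W$. Take the equations described in Proposition \ref{reduce}(a), multiply them by the conjugates of $T\dot\rho/\rho$, $\dot\bu$, $\dot T/T$, $\dot\lambda$, and take real parts. The viscous terms can be integrated by parts, because for any smooth matrix $\mathsf Q$,
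\[
h\langle\dot W,\mathsf Q\dot W\rangle'=\langle P_0\dot W,\mathsf Q\dot W\rangle+\langle\dot W,\mathsf QP_0\dot W\rangle+O(h)|\dot W|^2.
\]
This gives a Hermitian form $H^\sharp=H+O(h)$ such that, along solutions of \eqref{slow},
\begin{align}\label{energy}
H^\sharp(\dot W)'\le(C+O(h))|\dot W|^2-2B\,\Pi(\dot W),
\end{align}
with $C$ independent of $B$.

The form $\Pi$ is positive definite on the convective subspace. Indeed, there $\nabla$ is a nonzero scalar vector and $\dot p=0$. It is also positive definite on the acoustic subspace. That subspace is invariant under $P_0$, its vectors are determined by $(\dot\bu,\dot T)$, and $P_0$ is invertible if $\he=0$. By compactness both statements are uniform in $x\in[0,\infty]$ and in $(\zeta,\he)$.

Now \eqref{energy} is an inequality between Hermitian forms at each $x$, and in Lemma \ref{block} the off-diagonal blocks of $P/h$ are $O(h)$. We can therefore restrict it to the two blocks. Let $H_a^\sharp,H_c^\sharp$ be the restrictions of $H^\sharp$, and fix $B=B_\sharp$ large. For any fixed $t\in(0,1]$ and small $h$ we get $(H_a^\sharp+tH_c^\sharp)'\le-\frac t2|\dot W|^2$. If $\tau$ is an eigenvalue, integration gives
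\begin{align}\label{L2}
\tfrac t2\|\dot W\|^2_{L^2(0,\infty)}\le H_a(\dot W_0^a)+tH_c(\dot W_0^c)+o(1).
\end{align}

\textbf{2. }By \eqref{uv} below,
\[
(\zeta^2+\he^2u^2)H_a=m|\dot\chi|^2-\frac{uS}{\rho c^2}|\dot p|^2+2\zeta\Im(\overline{\dot p}\,\dot\chi).
\]
Suppose $S(0)\le0$. Put $\ell^2=-S(0)/\zeta^2\in[0,1]$ and $n=\ell^2+M^{-2}\in(0,2)$. On the leading term of \eqref{W0}, the right side equals $m\zeta^4(n^2+4\kappa^2\ell^2-4n)$. By \eqref{znd}, $\kappa(0)^2$ is a convex function of $M^{-2}\in[0,1]$, less than $\frac12$ at $0$ and equal to $1$ at $1$. Hence $4\kappa^2\ell^2\le2(1+M^{-2})\ell^2\le2n$, and the right side is at most $m\zeta^4n(n-2)<0$.

By continuity there is $\delta_1>0$ such that $H_a(\dot W_0^a)\le-\delta_1$ whenever $S(0)\le\delta_1$ and $h$ is small. For small $t$ this contradicts \eqref{L2}.

\textbf{3. }Suppose $S(0)\ge\delta_1$. On a fixed interval $[0,x_1]$ we have $-\Re k_1\ge c_1>0$. The component $y=t_1\cdot\dot W$ satisfies $hy'=-k_1y+O(h)|\dot W|$, so $(|y|^2)'\ge c_1h^{-1}|y|^2-Ch|\dot W|^2$. By \eqref{L2}, $\|\dot W\|_{L^2}$ is bounded. Thus $|y(x)|^2\ge e^{c_1x/h}(|L_1|^2-o(1))$, which contradicts that bound.
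\end{proof}

\section{Neutral curves and nonresonance}\label{neutral}

From now on Assumption \ref{A2} is in force. We call $(\omega,\eps,\mu)$ \emph{nonresonant} if $ik\omega$ is not an eigenvalue at wavenumber $n\eps$ whenever
\begin{align}\label{harm}
k,n\ge0,\qquad k\in\mathbb Z,\quad n^2\in\mathbb Z,\qquad (k,n)\ne(0,0),(1,1).
\end{align}
Noninteger values of $n$ are included for the three-dimensional problem.

\begin{prop}\label{curve}
Let $J_0$ be a neighborhood of $\zeta_*$. There are positive constants $j_0,c_0$ and $c_1<c_2$ such that for each $j\ge j_0$ there is a path $\Gamma_j:[0,\infty)\to\{(\omega,\eps,\mu)\}$ with the following properties.

a) At each point of $\Gamma_j$, $i\omega$ is an eigenvalue at wavenumber $\eps$ with one-dimensional eigenspace. For nearby $(\eps,\mu)$ there is just one nearby eigenvalue $\tau_j(\eps,\mu)$, and it is real-analytic. Moreover $\omega/\eps\in J_0$, and uniformly on $\Gamma_j$ as $j\to\infty$,
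\begin{align}\label{asym}
\eps\beta_1(\omega/\eps)=2\pi j-\tfrac\pi2\operatorname{sgn}r(\zeta_*)+o(1),\qquad
\mu\eps^2\beta_4(\omega/\eps)=G(\omega/\eps)+o(1).
\end{align}

b) Along $\Gamma_j$, $\mu$ tends to $0$ and takes every value in $(0,c_0^2j^{-2}]$. Also $\eps$ takes every value in $[c_1j,c_2j]$, and for these values $\mu\eps^2$ is bounded above and below independently of $j$.

c) Outside a subset of $[0,\infty)$ with no accumulation point, the points of $\Gamma_j$ are nonresonant, and $\Re\tau_j$ changes sign there both as a function of $\eps$ and as a function of $\mu$.
\end{prop}

\begin{proof}
\textbf{1. }Since $G=-\infty$ at the zeros of $r$, we have $r(\zeta_*)\ne0$, and $G$ is analytic near $\zeta_*$. Take $\delta$ from Theorem \ref{linear} for $\zeta$ near $\zeta_*$ and $C_0=1$, and reduce it so that $\delta<1$ and $\delta\beta_3<\pi$. Next choose $B_1>0$ small. Then choose a small closed interval $J$ in the interior of $J_0$, with $\zeta_*$ as the only zero of $G$ in $J$, and with endpoints $\zeta_a,\zeta_b$ satisfying $G(\zeta_a)<0<G(\zeta_b)$. We can arrange that
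\[
G<B_1\beta_4\ \text{ on }J,\qquad |G-B\beta_4|<\tfrac12\delta\beta_3\ \text{ on }\cQ:=J\times(0,B_1].
\]
For each $j$, formula \eqref{quant} and $\mu=B/\eps^2$ make $(\zeta,B)$ analytic coordinates for $(\eps,\mu)$. By \eqref{V2}, for large $j$ and $(\zeta,B)\in\cQ$, the function $V$ has exactly one zero in $|\nu|\le\delta$, namely
\begin{align}\label{nuj}
\nu_j=(G-B\beta_4)/\beta_3+o(1).
\end{align}
Put $\tau_j=i\zeta\eps+\nu_j$. Near a point where $\Re\tau_j\ge0$, it is the only nearby zero of the function $D$ of Lemma \ref{evans}. It is therefore the mean of the roots of a Weierstrass polynomial of $D$, and so it is real-analytic. The set $\{\Re\tau_j\ge0\}$ is closed in $\cQ$, by continuity of $D$. Hence $\{\Re\tau_j>0\}$ and $\{\Re\tau_j<0\}$ are open, and $Z=\{\Re\tau_j=0\}$ is a closed real-analytic subset of $\cQ$.

By \eqref{nuj}, $\Re\tau_j<0$ on the sides $\zeta=\zeta_a$ and $B=B_1$. In particular $Z$ has empty interior. On the side $\zeta=\zeta_b$ we have $\Re\tau_j>0$ for small $B$.

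\textbf{2. }We use the local structure of the zero set of a nonzero real-analytic function of two variables, which follows from the theorems of Weierstrass and Puiseux. Near each of its points, the set consists of that point and finitely many branches through it. Each branch is an injective analytic image of an interval, is regular away from the point, and belongs to one irreducible factor of the function. The function changes sign across both halves of a branch or across neither, according to the parity of the exponent of that factor. Thus branches can be continued uniquely through singular points, as in analytic global bifurcation theory \cite{BT}.

Move $\zeta_b$ slightly, so that the side $\zeta=\zeta_b$ meets $Z$ only at regular points and transversally. On this side $\Re\tau_j$ has an odd number of sign changes. From each of them follow the curve into $\cQ$. It cannot reach the other two sides. It cannot run twice over an arc, since continuation is unique in both directions. So it either returns to $\zeta=\zeta_b$ at a different sign change, or eventually leaves every compact subset of $\cQ$. The first alternative pairs off the sign changes. Hence the second holds for at least one curve, and along that curve $B\to0$.

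Call this curve $\Gamma_j$, and set $\omega=\Im\tau_j=\zeta\eps+o(1)$. Part (a) follows from \eqref{nuj} and Proposition \ref{reduce}. The curve starts at $B=G(\zeta_b)/\beta_4(\zeta_b)+o(1)$, and it ends within $o(1)$ of $\zeta=\zeta_*$. So for large $j$ the coordinate $\zeta$ runs through any given compact interval strictly between $\zeta_*$ and $\zeta_b$. Since $\beta_1'>0$, part (b) follows.

\textbf{3. }We claim that for $j\ge j_0$ and each pair \eqref{harm}, there is at least one point of $\Gamma_j$ at which $ik\omega$ is not an eigenvalue at wavenumber $n\eps$.

First let $k^2+n^2$ be large. The continuous function $\mu(k^2\omega^2+n^2\eps^2)$ tends to $0$ along $\Gamma_j$. At the initial point it is at least a fixed positive multiple of $k^2+n^2$. So there is $N_0$, independent of $j$, such that for $k^2+n^2\ge N_0$ it equals $B_\sharp$ somewhere. At that point Proposition \ref{damp} applies, with $h=(k^2\omega^2+n^2\eps^2)^{-1/2}=O(1/j)$.

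\textbf{4. }Finitely many pairs remain, so we may increase $j_0$ for each of them. We apply Theorem \ref{linear} with $\nu=0$. If $n=0$, then $V=1+o(1)$. If $n>0$, the parameters are
\[
h=1/(n\eps),\qquad \zeta'=\frac kn\frac\omega\eps=\frac kn\zeta+O(1/j),\qquad B'=n^2B.
\]
If $k=n\ge2$, take the initial point of $\Gamma_j$. There the second term of \eqref{V} has modulus $\exp(-(n^2-1)G(\zeta_b))+o(1)$, so $V\ne0$.

If $k\ne n$, choose a nondegenerate compact interval $J'$ strictly between $\zeta_*$ and $\zeta_b$ such that $\frac knJ'$ misses $\cE$. If $\frac knJ'$ also misses $I$, then $V=1+o(1)$ for $\zeta\in J'$. Otherwise $\frac knJ'\subset I$. Since $r$ is real, the equation $V=0$ then forces
\begin{align}\label{phase}
n\eps\beta_1(\zeta')\in\tfrac\pi2+\pi\mathbb Z+o(1).
\end{align}
The left side is continuous on $\Gamma_j$, and it equals
\[
2\pi jn\,\beta_1(\tfrac kn\zeta)/\beta_1(\zeta)+O(1).
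\]
The quotient here is not constant on $J'$. If it were, it would be constant on the whole interval $I\cap\frac nkI$, by analyticity. But at the left endpoint of that interval exactly one of its two terms tends to $0$. Thus for large $j$ the left side of \eqref{phase} sweeps out an interval of length greater than $\pi$ as $\zeta$ crosses $J'$. So \eqref{phase} fails somewhere, and the claim is proved.

\textbf{5. }By Lemma \ref{evans}(b), the points of $\Gamma_j$ at which a given pair $(k,n)$ resonates are locally the zeros of an analytic function of the curve parameter. By the claim they are isolated. By Lemma \ref{HF}, only finitely many pairs can resonate on a compact part of $\Gamma_j$. We discard all these points. We also discard the singular points of $Z$ and the critical points of $\eps$ and $\mu$ along $\Gamma_j$, which are isolated because neither function is constant. At the remaining points, the lines $\eps=\rm const$ and $\mu=\rm const$ cross $Z$ transversally. This proves (c).
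\end{proof}

\section{The Bifurcation Theorem}\label{bif}

Suppose $i\omega_*$ is an eigenvalue of $\bar W^{\mu_*}$ at wavenumber $\eps_*$, with eigenfunction $V_*$. Put $\cW=\Re\big(V_*(x)e^{i(\omega t+\eps y)}\big)$, and let $\cW^\flat$ be its image under $(y,v)\mapsto(-y,-v)$.

\begin{defn}
A triple $(\omega_*,\eps_*,\mu_*)$ of positive numbers is a \emph{bifurcation point in $\eps$} if the following holds for each $l\geq2$. For all small $A>0$ there are a spinning and a cellular detonation of class $C^l$, with $\mu=\mu_*$, which have the respective forms
\begin{align}\label{form}
W=\bar W^\mu+A\cW+O(A^2),\qquad W=\bar W^\mu+A(\cW+\cW^\flat)+O(A^2)
\end{align}
uniformly in $(t,x,y)$, and whose parameters $(\omega,\eps,\mu)$ tend to $(\omega_*,\eps_*,\mu_*)$ as $A\to0$. A \emph{bifurcation point in $\mu$} is defined in the same way, with $\eps=\eps_*$ fixed in place of $\mu$.
\end{defn}

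\begin{theo}\label{main}
Suppose Assumptions \ref{A1} and \ref{A2} hold, and let $J_0$ be a neighborhood of $\zeta_*$.

a) There are $j_0,c_0>0$ and a set $\mathcal M\subset(0,\infty)$ with no accumulation point other than $0$, with the following property. For every $\mu\notin\mathcal M$ and every integer $j$ with $j_0\le j\le c_0\mu^{-1/2}$, there is a bifurcation point $(\omega_j,\eps_j,\mu)$ in $\eps$. It satisfies $\omega_j/\eps_j\in J_0$ and \eqref{asym}. In particular these points are distinct, and $\eps_j$ is comparable to $j$.

b) For every width $w_0>0$ outside a countable set, and all large integers $n$, there is a bifurcation point $(\omega_n,n\pi/w_0,\mu_n)$ in $\mu$, with $\mu_n$ comparable to $n^{-2}$.

c) At each of these points there also bifurcate, with the same parameter held fixed, time-periodic solutions of the three-dimensional system which are periodic in both transverse variables and have the symmetries of a square. Their leading term is $\bar W^\mu$ plus $A$ times the sum of the four images of $\cW$ under the rotations of the square.
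\end{theo}

\begin{proof}
\textbf{1. }We show that every point at which the conclusions of Proposition \ref{curve}(c) hold is a bifurcation point in $\eps$ and in $\mu$. This implies (a). Indeed, for any $\mu_1>0$ only finitely many $j$ are relevant to the range $\mu\geq\mu_1$, and the part of each $\Gamma_j$ in that range contains finitely many exceptional points. It also implies (b), since the intervals $[c_1j,c_2j]$ cover a half-line and the exceptional values of $\eps$ are countable.

Fix such a point. Let $\mathsf p$ denote the free parameter, either $\eps$ or $\mu$, and let $(\omega,\mathsf p)$ vary near $(\omega_*,\mathsf p_*)$. Rescale $t$ and $y$ to have period $2\pi$, and put
\[
\bar D=\omega\partial_t+\bar u\partial_x,\qquad \nabla=(\partial_x,\eps\partial_y).
\]
Fix a large integer $N$ and a small $\delta_0>0$. Let $\cA^s$ be the space of real functions $f=\sum f_{kn}(x)e^{i(kt+ny)}$ with
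\[
\sum_{k,n}(1+k^2+n^2)^N\sum_{i\le s}(1+n^2)^{s-i}\|\partial_x^if_{kn}\|^2_{H^0_{\delta_0}}<\infty.
\]
Define $\cB^s$ in the same way, with the unweighted $L^\infty$ norm in place of the $H^0_{\delta_0}$ norm. Then $\cA^{s+1}\subset\cB^s$. The spaces $\cA^1,\cB^0,\cB^1$ are Banach algebras, $\cB^s\cA^s\subset\cA^s$, and composition with smooth functions acts smoothly on $\cA^1$. Set
\[
\cX=\{(\dot\rho,\dot U):\ \dot\rho\in\cA^1,\ \dot U\in\cA^2,\ \partial_t\dot U\in\cA^0\},\qquad \cY=\cA^1\times(\cA^0)^4.
\]
We restrict these spaces either to functions of $(x,t+y)$ or to functions with the reflection symmetry. All constructions below respect both classes. In either class, the coefficients with $|k|=|n|=1$ are determined by the $(1,1)$ coefficient.

\textbf{2. }We remove the loss of derivatives by a Lagrangian change of variables. Lagrangian coordinates were used for this purpose in one dimension in \cite{TZ2}. Here we use the displacement relative to the planar flow, as in \cite{AM}, and we keep the density as a separate unknown.

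Given $\dot W\in\cX$, let $X=(X_1,X_2)$ be the solution of
\[
\bar DX-\bar u'X_1e_1=\dot\bu,\qquad X|_{x=-\infty}=0.
\]
Thus $X_1=\bar u\bar D^{-1}(\dot u/\bar u)$ and $X_2=\bar D^{-1}\dot v$. Since $\bar u$ is bounded below, $\bar D^{-1}$ acts on each Fourier coefficient as an integral operator with uniformly bounded kernel. It commutes with $\bar u\partial_x$ and $\partial_y$. Hence $\|X\|_{\cB^2}+\|\partial_tX\|_{\cB^1}\le C\|\dot W\|_\cX$. For small $\dot W$ define, in the physical variables,
\[
\tilde W=\bar W+\dot W+X_1\bar W',\qquad W=\tilde W\circ({\rm id}+X)^{-1}.
\]
The velocity component of $\tilde W$ equals $\bar D({\rm id}+X)$. So $\cP(W)\circ({\rm id}+X)$ is obtained from $\cP(\tilde W)$ by replacing $D_t$ with $\bar D$ and $\nabla$ with $(I+\nabla X)^{-t}\nabla$. To first order $W=\bar W+\dot W$. Therefore
\[
\cP(W)\circ({\rm id}+X)=L\dot W+\mathsf N(\dot W),
\]
where $L$ acts on the $(k,n)$ coefficient as $L(ik\omega,n\eps)$, and $\mathsf N$ is at least quadratic.

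The first component of $\mathsf N$ contains no derivative of $\dot\rho$, and only first derivatives of $\dot\bu$ and $X$. The other components are linear in $\nabla\dot\rho$, $\partial_t\dot U$, $\nabla^2\dot U$ and $\nabla^2X$. The function $X$ need not decay, but it always multiplies a decaying factor. The product rules of step 1 show that $\mathsf N$ maps a small ball of $\cX$ into $\cY$, with
\begin{align}\label{lip}
\|\mathsf N(\dot W_1)-\mathsf N(\dot W_2)\|_\cY\le C(\|\dot W_1\|_\cX+\|\dot W_2\|_\cX)\|\dot W_1-\dot W_2\|_\cX.
\end{align}
For fixed $\dot W$, the coefficients of $X$ and their first two derivatives depend continuously on $(\omega,\mathsf p)$, locally uniformly in $x$. They have a majorant independent of $(\omega,\mathsf p)$. By dominated convergence, multiplication by $X$ and its derivatives is strongly continuous. Hence $\mathsf N(\dot W)\in\cY$ is continuous in $(\omega,\mathsf p)$.

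\textbf{3. }Choose $\chi_1,\dots,\chi_4\in C_c^\infty(\R;\R^5)$, each even or odd under the reflection, with $\int Q(\bar W^{\mu_*})\chi_i\,dx=e_i$. Choose $\psi$ outside the range of $L(i\omega_*,\eps_*)$. For $b\in\mathbb C$, let $\Psi b$ be the element of our symmetry class which has $(1,1)$ coefficient $b\psi$ and contains only modes with $|k|=|n|=1$. Given $f\in\cY$ and $A\in\R$, consider the problem
\begin{align}\label{border}
L\dot W+\sum_i\varkappa_i\chi_i+\Psi b=f,\qquad \dot W_{00}\perp(\bar W^{\mu_*})',\qquad \langle\dot W_{11}-\tfrac A2V_*,V_*\rangle=0
\end{align}
for $(\dot W,\varkappa,b)\in\cX\times\R^4\times\mathbb C$. It can be solved one mode at a time. For large $(k,n)$ we use Lemma \ref{HF}. For $(0,0)$ we use Lemma \ref{evans}(c). For $(1,1)$ the operator has index zero and a one-dimensional kernel, so the bordered operator is invertible. The finitely many other modes are invertible by nonresonance. The solution operator is thus uniformly bounded near $(\omega_*,\mathsf p_*)$. It is strongly continuous in the parameters, because it is continuous on each mode.

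By \eqref{lip} and the contraction principle, \eqref{border} with $f=-\mathsf N(\dot W)$ has a solution of size $O(A)$, continuous in $(\omega,\mathsf p)$. Moreover
\begin{align}\label{b}
b=A\,e(i\omega,\mathsf p)+O(A^2),
\end{align}
where $e(\tau,\mathsf p)$ is the value of $b$ in the $(1,1)$ problem with $f=0$, $A=1$, and $i\omega$ replaced by $\tau$.

\textbf{4. }We solve $b=0$ by a winding number argument, as in topological proofs of the Hopf theorem \cite{AY}. The function $e$ is holomorphic in $\tau$, is continuous in $\mathsf p$, and vanishes exactly at $\tau=\tau_j(\mathsf p)$. So it equals $(\tau-\tau_j(\mathsf p))^d$ times a nonvanishing continuous function, for some $d\ge1$. Since $\Re\tau_j$ changes sign, the map $(\omega,\mathsf p)\mapsto i\omega-\tau_j(\mathsf p)$ has winding number $\pm1$ on every small circle about $(\omega_*,\mathsf p_*)$. By \eqref{b}, for each such circle and all small $A$, the function $b$ vanishes somewhere inside it.

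To obtain the error term in \eqref{form} we make one clarification. The leading coefficient of $\dot W$ is the solution of the $(1,1)$ problem at the chosen parameters $(\omega,\mathsf p)$. This solution tends to $\frac12V_*$ as $A\to0$, and in \eqref{form} the function $V_*$ is understood to be continued to nearby parameters in this way.

\textbf{5. }The equation for $X$, the continuity equation and the four parabolic equations can be solved for $\partial_xX$, $\partial_x\tilde\rho$ and $\partial_x^2\tilde U$. Each use of them gains one $x$-derivative at the cost of at most two $(t,y)$-derivatives. So $W\in C^l$ if $N$ is large. The same argument gives $\|\tilde W-\bar W\|_{C^1}=O(A)$. Hence $W=\bar W+\dot W+O(A^2)$, which is \eqref{form}.

It remains to show that $\varkappa=0$. We have $\cP(W)=-\sum\varkappa_i\chi_i\circ({\rm id}+X)^{-1}$. Multiply by $Q(W)$, integrate in $x$, and average over a period in $t$ and $y$. The left side gives the difference of the conserved fluxes at $W_\infty$ and $W_-$, which is zero. The right side gives $-(I+o(1))\varkappa$. Thus $\varkappa=0$, and $W$ solves \eqref{rNS}.

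\textbf{6. }For (c), use Fourier series in $t$ and both transverse variables, restricted to functions with the symmetries of the square. After a rotation, the operator on the mode $(k,\mathbf n)$ is the direct sum of $L(ik\omega,|\mathbf n|\eps)$ and the scalar operator $\bar\rho\bar D-\mu d_1\Delta$, which acts on the velocity component orthogonal to $\mathbf n$. For $(k,\mathbf n)\ne0$ the scalar operator has index zero. It is injective by the energy identity, since $\bar\rho\bar u=m$ is constant, and it satisfies the estimate of Lemma \ref{HF}. On the zero mode it is injective, and its cokernel corresponds to conservation of the third momentum component; this adds a fifth multiplier $\varkappa_5$. The critical modes $|k|=|\mathbf n|=1$ are again determined by a single coefficient, and \eqref{harm} covers all the others. Steps 2--5 now apply unchanged.
\end{proof}

\noindent\textbf{Applications.} Suppose $\kappa(\infty)^2>1/(\gamma+2)$ and $a'(0)>0$. The first condition holds at all speeds close enough to the Chapman--Jouguet speed. Then $a$ has an interior maximum at a point $x_M$, where $\kappa^2=1/(\gamma+2)$. Since $a$ and $T$ are quadratic functions of $u$, a short computation gives the temperature $T_M$ at $x_M$ and the value $\ell_M$ of $\ell$ at $\zeta=\zeta_M$:
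\[
T_M=\frac{(\gamma+2)(1+\gamma M^2)^2}{4(\gamma+1)^2M^2}\,T_-,\qquad \ell_M=\frac{(2-\gamma)M^2-3}{1+\gamma M^2}.
\]

\begin{cor}\label{arr}
Suppose Assumption \ref{A1} holds, with $\phi=k_0e^{-E/T}$ for $T>T_a$. Suppose
\[
1<\gamma\le\tfrac75,\qquad M\ge4,\qquad \kappa(\infty)^2>\frac1{\gamma+2},\qquad \ell_M^2-2\kappa(0)\ell_M+M^{-2}\ne0.
\]
Then the conclusions of Theorem \ref{main} hold for every $E>T_M$, with at most one exception. There is no exception if $a(\infty)\le a(0)$.
\end{cor}

\begin{proof}
By \eqref{znd}, $a'(0)>0$ and $\kappa(0)M>1$. So the numerator of $r$ is positive at $\ell=0$ and negative at $\ell=1/M$. Our hypotheses give $\ell_M\ge11/39>1/M$. Hence $r$ has a zero in $I$, at which $G=-\infty$.

At $x=x_M$ and $\zeta=\zeta_M$, formula \eqref{gains} gives $g=\frac12u'(\gamma-1)(1-\kappa^2)(E/T_M-1)>0$. This is Erpenbeck's condition for instability in case M. Since $\int_0^{x_*}dx/\sigma\to\infty$ as $\zeta\to\zeta_M$, and $r(\zeta_M)\neq0$, we have $G\to+\infty$. Thus $G$ changes sign between the last zero of $r$ and $\zeta_M$.

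Assumption \ref{A2} can now fail only if $\zeta_\infty\in I$ and $G(\zeta_\infty)=0$. Taking $u$ as the variable of integration in $\beta_2$ shows that $G(\zeta_\infty)$, when finite, is affine and strictly increasing in $E$.
\end{proof}

For $\gamma=1.2$ and $q=E=50\,T_-$, the Chapman--Jouguet Mach number is $6.216\ldots$. There $T_M\approx9.6\,T_-$, $\ell_M^2-2\kappa(0)\ell_M+M^{-2}\approx-0.009$ and $a(\infty)=0$. So the corollary applies, with no exception, at all sufficiently small overdrives.

\appendix
\section{Appendix}

\subsection{A high frequency estimate at fixed viscosity}

Put $\|f\|_s^2=\sum_{i\le s}(1+\eps^2)^{s-i}\|\partial_x^if\|^2_{H^0_{\delta_0}}$. The following estimate is of the type introduced in \cite{MN}.

\begin{lem}\label{HF}
Let $\mu$ lie in a compact subset of $(0,\mu_0)$, and let $\delta_0\geq0$ be small. There is $C$ such that for real $\omega,\eps$ with $\omega^2+\eps^2\ge C$, the operator $L(i\omega,\eps)$ is invertible, and the solution of $L\dot W=(f^\rho,f^U)$ satisfies
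\[
\|\dot\rho\|_1+\|\dot U\|_2+|\omega|\,\|\dot U\|_0\le C(\|f^\rho\|_1+\|f^U\|_0).
\]
\end{lem}

\begin{proof}
\textbf{1. }Conjugation by the weight changes $L$ by $O(\delta_0)$ in these norms, so we may take $\delta_0=0$. Let $\nabla=(\partial_x,i\eps)$ and
\[
\mathsf n=\|f^\rho\|_1+\|f^U\|_0+\|\dot U\|_1+\|\dot\rho\|_0.
\]
Pair the parabolic equations with $i\omega\dot U$. The second order terms have constant coefficients and contribute nothing to the real part. So $|\omega|\|\dot U\|_0\le C(\mathsf n+\|\nabla\dot\rho\|_0)$. Ellipticity gives the same bound for $\|\dot U\|_2$, and the continuity equation gives it for $|\omega|\|\dot\rho\|_0$.

\textbf{2. }Take the gradient of the continuity equation, and eliminate $\nabla\Div\dot\bu$ by the momentum equation. With $d=\mu(d_1+d_2)$ we obtain
\[
\Big(i\omega+\bar u\partial_x+\frac{\bar p}d+O(|\bar u'|)\Big)\nabla\dot\rho=-\frac{\bar\rho}d\big(i\omega\bar\rho\dot\bu+\mu d_1\operatorname{curl}\operatorname{curl}\dot\bu\big)+O_{L^2}(\mathsf n).
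\]
Pair this with $\exp(-K\int_{-\infty}^x|\bar u'|)\,\nabla\dot\rho$. For large $K$ the derivative of the weight absorbs the terms $O(|\bar u'|)$, so the left side controls $\|\nabla\dot\rho\|_0^2$. In the curl term we integrate by parts once; the derivative falls only on the coefficients. In the term with $i\omega\dot\bu$ we move $\nabla$ onto $\dot\bu$ and $i\omega$ onto $\dot\rho$. By step 1 both terms are at most $C\mathsf n(\mathsf n+\|\nabla\dot\rho\|_0)$. Hence $\|\nabla\dot\rho\|_0\le C\mathsf n$.

\textbf{3. }We now have $\|\dot\rho\|_1+\|\dot U\|_2+|\omega|\|\dot W\|_0\le C\mathsf n$. By interpolation, the terms $\|\dot U\|_1+\|\dot\rho\|_0$ in $\mathsf n$ can be absorbed when $\omega^2+\eps^2$ is large. This proves the estimate, and invertibility follows from Lemma \ref{evans}(a).
\end{proof}

\subsection{Coefficients of the acoustic block}\label{coeff}

\begin{proof}[Proof of Lemma \ref{block}]
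\textbf{1. }First omit the terms containing $\nu$ and $B$. With $\mathsf D=i\zeta+hu\partial_x$, the linearized equations for pressure and velocity are
\[
\mathsf D\dot p+\rho c^2(h\dot u'+i\he\dot v)=hR_p,\qquad \mathsf D\dot u+h\dot p'/\rho=hR_u,\qquad \mathsf D\dot v+i\he\dot p/\rho=0,
\]
where $R_p,R_u$ are of order zero. They imply
\begin{align}\label{ac}
\begin{split}
ah\dot\chi'&=i\zeta u\dot\chi-S\dot p/\rho+h\big[i\zeta(R_p/\rho-uR_u)-i\he au'\dot v\big],\\
ah\dot p'&=i\zeta u\dot p-\rho c^2\dot\chi+h\big[\rho c^2R_u-uR_p\big],
\end{split}
\end{align}
while $\mathsf D\dot W^c=O(h)\dot W$. This gives the stated form of $P_0$. Its two blocks have disjoint spectra, because $\Omega:=\zeta^2+\he^2u^2>0$. So a change of variables $I+O(h)$ removes the off-diagonal blocks of the full matrix $P_1$, and it leaves the diagonal blocks unchanged.

\textbf{2. }On the acoustic subspace we have $\dot\rho=\dot p/c^2$, $\dot T=(\gamma-1)\dot p/\gamma\rho$, and
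\begin{align}\label{uv}
\dot u=-\frac{i\zeta\dot\chi+\he^2u\dot p/\rho}\Omega,\qquad \dot v=\frac{i\he u\dot\chi-\he\zeta\dot p/\rho}\Omega.
\end{align}
The inviscid pressure equation is $D_tp+\gamma p\Div\bu=(\gamma-1)q\rho\lambda\phi$. On $w$ its right side equals $\rho au'$, and $p'=-\rho uu'$. Hence on the acoustic subspace
\[
R_p=\rho uu'\dot u+u'\dot p\,\big[(1-\kappa^2)(1+(\gamma-1)\Theta)-\gamma\big],\qquad R_u=-u'\dot u-\frac{uu'\dot p}{\rho c^2}.
\]
Insert these in \eqref{ac}, with $\he=1$. The off-diagonal entries of $aP^a$ are
\[
-\frac1\rho\Big(S-ih\zeta u'\Big[\frac{a-2u^2}\Omega+(\gamma-1)\big((1-\kappa^2)\Theta-1\big)\Big]\Big),\qquad
-\rho c^2\Big(1-ih\zeta u'\frac{1+\kappa^2}\Omega\Big).
\]
Since $S=c^2-\Omega$, their product is $c^2(S-2ih\zeta g)+O(h^2)$. The diagonal entries do not affect $R$.

\textbf{3. }The quantity $R$ is linear in $P_1$. The terms containing $\nu$ and $B$ involve no derivative of the profile, so their contribution can be read off from the eigenvalues of the frozen matrix. Where $S=-\sigma^2<0$, the acoustic eigenvalues of $P_0$ are $k_\pm=i(\zeta u\pm c\sigma)/a$. They correspond to plane sound waves with squared wavenumber $h^{-2}c^2(\zeta\pm\kappa\sigma)^2/a^2$.

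On such a wave the viscous terms add $\mu(d_1+d_2)\Delta\dot\bu/\rho$ to the velocity equation and $\mu(\gamma-1)^2d_3\Delta\dot p/\gamma\rho$ to the pressure equation. To first order this has the same effect as increasing $\nu$ by the classical attenuation rate $Bb_0c^2(\zeta\pm\kappa\sigma)^2/2\rho a^2$. A unit increase of $\nu$ moves $k_\pm$ by $\pm hc(\zeta\pm\kappa\sigma)/a\sigma$. Therefore $\frac12(k_+-k_-)$ moves by
\[
h\,\frac{c\zeta}{a\sigma}\,(\nu+Bg_v).
\]
By the definition of $R$, this shift is $hc/(2ia\sigma)$ times the contribution to $R$. So that contribution is $2i\zeta(\nu+Bg_v)$, and \eqref{R} follows.
\end{proof}

\end{document}
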